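# Second-order Asymptotics of Entanglement-Assisted Communication and Simulation for Arbitrary Quantum Channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider classical communication over $n$ uses of a finite-dimensional quantum channel, with unlimited shared entanglement and a fixed error probability $\epsilon$. Datta, Tomamichel and Wilde found an achievable second-order rate for this problem. They proved a matching converse for covariant channels and left the general converse open. We prove it for every channel and every $\epsilon\in(0,1)$. We also determine the second-order term of the quantum reverse Shannon theorem when the error is measured in purified distance. The main technical step is a central limit-type bound for a quantum generalized log-likelihood ratio. The bound is uniform over permutation-invariant inputs, which may be entangled across the channel uses.

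## I. Introduction

Entanglement-assisted communication is the closest quantum counterpart of Shannon's channel coding problem, since its capacity $C$ has a single-letter formula for every channel [1]. Here we fix the error probability and ask for the term of order $\sqrt n$ in the logarithm of the largest code size. An achievable value of this term was given in [2]. The obstacle to a converse is that the sender may entangle the $n$ inputs, so the information density need not be a sum of independent terms. We show that such inputs bring no gain at order $\sqrt n$.

### A. Related works

For classical discrete memoryless channels, the second-order term is known from [3]–[5]. The second-order form of the quantum Stein lemma is due to Tomamichel and Hayashi [6] and to Li [7]. Tomamichel and Tan [8] treated classical-quantum channels. In each of these problems, the converse deals with product states.

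For entanglement-assisted communication, the strong converse was proved in [9]–[11], and Matthews and Wehner [12] gave a finite-length converse that involves an optimization over all $n$-letter inputs. The closest work to the present one is that of Datta, Tomamichel and Wilde [2]. They proved the lower bound (3) below and showed that it is tight for covariant channels, where symmetry removes the optimization over inputs. Ramakrishnan, Tomamichel and Berta [13] obtained moderate deviation expansions, in which the error tends to $0$ or $1$. For general channels, the usual reduction to product inputs is the post-selection technique [14]. It multiplies the error by a polynomial in $n$, so it does not give the second-order term at a constant error.

The quantum reverse Shannon theorem [9], [10] states that the classical communication cost of simulating a channel with free entanglement is also $C$. Its moderate deviations and error exponent in purified distance were studied in [13] and [15]. A second-order expansion for classical channels, in total variation, was obtained in [16]. To the best of our knowledge, neither second-order term was known for general quantum channels.

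Our starting point is an idea from composite hypothesis testing. Pan, Li and Tan [17, Proposition 6] proved a central limit theorem for a log-likelihood ratio that is maximized over an uncountable set. They write it as a function of the type and linearize this function. The first-order optimality conditions then show that the movement of the optimizer contributes nothing at order $\sqrt n$. We follow this plan with Young diagrams in place of types. Here the optimality conditions remove the fluctuations of the input state, which are the ones that an entangled encoder can control.

### B. Main contributions

- First, we prove that the rate of [2] is second-order optimal for every finite-dimensional channel and every $\epsilon\in(0,1)$. The optimal input may be singular or non-unique. The converse also holds for non-signalling codes.
- Second, we determine the second-order cost of entanglement-assisted simulation of every such channel, with worst-case error measured in purified distance.
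- Third, we prove the central limit-type bound (Proposition 3) from which both results follow.

Our remainder terms are $o(\sqrt n)$. We do not obtain the third-order term, and we do not treat feedback or simulation in diamond norm.

Several tools are borrowed. The operator $\Omega$ below is Hayashi's universal state [18], up to polynomial weights. The splitting of a memoryless channel according to triples of Young diagrams appears in [9]. The reduction to almost i.i.d. vectors is Renner's exponential de Finetti argument [19]. The treatment of small deviations from a product state as bosonic modes is familiar from local asymptotic normality [20].

### C. Paper Outline

Section II defines the two problems. Section III bounds both in terms of the tail probability of one observable. Section IV states the central limit-type bound and derives the main theorem from it. The appendix proves that bound.

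## II. Problem Formulation

All Hilbert spaces are finite-dimensional, $d_X=\dim X$, and logarithms are natural. We identify a unit vector with its projector and omit identity factors. The standard Gaussian distribution function is $\Phi$.

Let $\mathcal N$ be a channel from $A$ to $B$, with Stinespring isometry $U:A\to B\otimes E$. Let $R$ be a copy of $A$, and put $\mathcal H=R\otimes A$ and $d=\dim\mathcal H$. For an operator $\rho$ on $\mathcal H^{\otimes j}$ and $X\in\{R,B,E\}$, we write $\rho^X$ for the marginal of $U^{\otimes j}\rho U^{\dagger\otimes j}$ on $X^{\otimes j}$. For commuting observables on $(RBE)^{\otimes j}$, we write $\mathsf P_\rho$ for their joint law in this output state.

For a unit vector $\theta\in\mathcal H$, define the vector
$$\iota(\theta):=\big(-\log\theta^R-\log\theta^B+\log\theta^E\big)U|\theta\rangle,$$
with logarithms taken on the supports, and let
$$I(\theta):=\langle U\theta,\iota(\theta)\rangle=H(\theta^R)+H(\theta^B)-H(\theta^E),\qquad V(\theta):=\|\iota(\theta)\|^2-I(\theta)^2. \tag{1}$$
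Since $U|\theta\rangle$ is pure, these are the relative entropy and the relative entropy variance of $\theta^{RB}$ with respect to $\theta^R\otimes\theta^B$. Both are continuous in $\theta$ (see Lemma 5).

Let $C:=\max_\theta I(\theta)$, and let $\Pi$ be the set of maximizers. Let $V_{\min}$ and $V_{\max}$ be the extreme values of $V$ on $\Pi$. Define the continuous function
$$G(\epsilon):=\max_{\theta\in\Pi}\sqrt{V(\theta)}\,\Phi^{-1}(\epsilon)=\begin{cases}\sqrt{V_{\min}}\,\Phi^{-1}(\epsilon),&\epsilon<1/2,\\ \sqrt{V_{\max}}\,\Phi^{-1}(\epsilon),&\epsilon\ge1/2.\end{cases} \tag{2}$$

*Communication.* A code with $M$ messages consists of a shared state on $T'T$, an encoding channel from $T'$ to $A^{\otimes n}$ for each message $w$, and a measurement $\{\Lambda_w\}$ on $B^{\otimes n}T$. The encoded states $\rho_w$ on $A^{\otimes n}T$ all have the same marginal $\rho_T$. The average error probability is
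$$1-\frac1M\sum_w\operatorname{tr}\big[\Lambda_w\,\mathcal N^{\otimes n}(\rho_w)\big].$$
Let $M^*(n,\epsilon)$ be the largest $M$ for which this can be at most $\epsilon$. The achievability theorem of [2] gives, for every channel and every $\epsilon\in(0,1)$,
$$\liminf_{n\to\infty}\frac{\log M^*(n,\epsilon)-nC}{\sqrt n}\ge G(\epsilon). \tag{3}$$

*Simulation.* A simulation with $S$ messages also starts from a shared state on $T'T$. The sender measures $A^{\otimes n}T'$ and sends the outcome $j\in\{1,\dots,S\}$. The receiver applies a channel $\mathcal D_j$ from $T$ to $B^{\otimes n}$. This defines a channel $\mathcal M$. With $F(\rho,\sigma):=\|\sqrt\rho\sqrt\sigma\|_1$, the purified distance between two channels is the metric
$$\Delta(\mathcal M,\mathcal M'):=\sup_\varphi\sqrt{1-F\big(\mathcal M(\varphi),\mathcal M'(\varphi)\big)^2}.$$
The supremum is over states $\varphi$ on $R'A^{\otimes n}$ with $R'$ arbitrary, and pure states suffice. Let $S^*(n,\epsilon)$ be the smallest $S$ for which $\Delta(\mathcal N^{\otimes n},\mathcal M)\le\epsilon$ is possible.

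## III. Finite-length Bounds

We call a channel $\mathcal M$ from $A^{\otimes n}$ to $B^{\otimes n}$ *$\lambda$-dominated* if there is a state $\tau$ such that
$$\mathcal M(\varphi)\le\lambda\,\varphi_{R'}\otimes\tau\quad\text{for all states }\varphi\text{ on }R'A^{\otimes n}.$$
This is a bound on the max-information of the channel [21]. The next lemma is known in essence; see [21], and see [22], [23] for the minimax step in part (b).

**Lemma 1.**

(a) *A channel produced by a simulation with $S$ messages is $S$-dominated.*

(b) *A $\lambda$-dominated channel can be simulated with $S$ messages to within purified distance $\sqrt{\lambda/S}$.*

(c) *Let $\mathcal M$ be $\lambda$-dominated, with $\Delta(\mathcal N^{\otimes n},\mathcal M)\le\sqrt p$ and $p\le 1$. Then every code for $\mathcal N^{\otimes n}$ with $M$ messages and error at most $\epsilon$ satisfies*
$$\sqrt{1-p}\le\sqrt\epsilon+\sqrt{\lambda/M}. \tag{4}$$

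We next construct a dominated channel close to $\mathcal N^{\otimes n}$. By Schur–Weyl duality, $X^{\otimes j}=\bigoplus_\nu\mathcal U_\nu\otimes\mathcal S_\nu$, where $\nu$ runs over Young diagrams and the $\mathcal S_\nu$ are irreducible representations of the symmetric group. Let $P_\nu^X$ be the projector onto the summand $\nu$, let $s_\nu:=\dim\mathcal S_\nu$, and put
$$\Omega_j^X:=\sum_\nu P_\nu^X/s_\nu .$$
We use the following standard properties [18].

- (P1) There are at most $(j+1)^{d_X}$ diagrams, and $\operatorname{tr}\Omega_j^X=\sum_\nu\dim\mathcal U_\nu\le(j+1)^{d_X^2}$.
- (P2) Each $P^X_\nu$ is a linear combination of permutation operators and commutes with all of them. Hence $\Omega_j^X$ commutes with every permutation-invariant operator, with $\Omega_k^X\otimes\mathbb I$, and with $\mathbb I\otimes\Omega^X_{j-k}$.
- (P3) Every permutation-invariant state $\rho$ satisfies $\rho\le\Omega_j^X$ and $\rho\le\Omega_k^X\otimes\Omega_{j-k}^X$.

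The first inequality in (P3) holds because $\rho=\bigoplus_\nu\rho_\nu\otimes\mathbb I/s_\nu$ with $\operatorname{tr}\rho_\nu\le1$. The second follows in the same way, using the permutations that preserve the two blocks.

Thus $\Omega_j^X$ dominates every i.i.d. state and has polynomial trace, so it plays the role of a maximized likelihood. Define the *generalized log-likelihood ratio* and its worst-case tail by
$$Z_j:=-\log\Omega_j^R-\log\Omega_j^B+\log\Omega_j^E,\qquad p_n(\gamma):=\max_{\Psi}\mathsf P_\Psi(Z_n>\gamma).$$
The maximum is over unit vectors in the symmetric subspace $\mathrm{Sym}^n(\mathcal H)$.

**Proposition 2.** *There is a constant $c$, depending only on the dimensions, with the following property. If $p_n(\gamma)\le p<1$, then there is a channel $\mathcal M$ with $\Delta(\mathcal N^{\otimes n},\mathcal M)\le\sqrt p$ that is $\lambda$-dominated for*
$$\lambda=(n+1)^c\,e^\gamma/(1-p).$$

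### A. Proof of Lemma 1

(a) Let $\zeta_j$ be the unnormalized state of $R'T$ when the outcome is $j$. Then $\sum_j\zeta_j=\varphi_{R'}\otimes\zeta_T$, where $\zeta_T$ is the marginal of the shared state. Hence
$$\mathcal M(\varphi)=\sum_j\mathcal D_j(\zeta_j)\le\varphi_{R'}\otimes\sum_j\mathcal D_j(\zeta_T),$$
and the last sum has trace $S$.

(b) Write $\hat B=B^{\otimes n}$. The parties share $S$ copies of a purification $|\tau\rangle_{\hat BB'}$, and the receiver holds $\hat B_1,\dots,\hat B_S$. Let $U':A^{\otimes n}\to\hat B\otimes E'$ dilate $\mathcal M$. Define two isometries on $A^{\otimes n}$:
$$W_1|x\rangle=|x\rangle|\tau\rangle^{\otimes S},\qquad W_2|x\rangle=\frac1{\sqrt S}\sum_{j=1}^S|j\rangle_J\,(U'|x\rangle)_{\hat B_jE'}\,|0\rangle_{B'_j}\bigotimes_{i\ne j}|\tau\rangle_{\hat B_iB_i'}.$$
Let $F_1$ and $F_2$ denote their output systems other than $\hat B_1,\dots,\hat B_S$.

The convex-split lemma [24] states the following. If a state $\omega$ satisfies $\omega_{R'\hat B}\le\lambda\,\omega_{R'}\otimes\tau$, then the uniform mixture of the states $\omega_{R'\hat B_j}\otimes\tau^{\otimes(S-1)}$ has fidelity at least $f:=(1+\lambda/S)^{-1/2}$ with $\omega_{R'}\otimes\tau^{\otimes S}$.

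Apply it to $\omega=\mathcal M(\varphi)$, where $\varphi$ purifies a state $\rho$ on $A^{\otimes n}$. Uhlmann's theorem gives
$$\min_\rho\ \max_{Y}\ \operatorname{Re}\operatorname{tr}\big[\rho\,W_2^\dagger YW_1\big]\ge f,$$
where $Y$ ranges over contractions from $F_1$ to $F_2$. The objective is bilinear and both sets are convex and compact. By the minimax theorem, a single $Y$ works for all $\rho$.

The sender applies a channel from $F_1$ to $F_2$ that has $Y$ as one of its Kraus operators. For every pure input $\varphi$, the resulting state has fidelity at least $f$ with $W_2|\varphi\rangle$. The sender then measures $J$ and sends the result, and the receiver outputs $\hat B_J$. These last steps turn $W_2|\varphi\rangle$ into $\mathcal M(\varphi)$ and cannot decrease fidelity. Finally, $1-f^2\le\lambda/S$.

(c) Let $a_w$ and $b_w$ be the probabilities of decoding $w$ correctly over $\mathcal N^{\otimes n}$ and over $\mathcal M$. Domination gives
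$$\sum_wb_w\le\lambda\sum_w\operatorname{tr}[\Lambda_w(\tau\otimes\rho_T)]=\lambda. \tag{5}$$
Monotonicity of the fidelity gives
$$\sqrt{1-p}\le\sqrt{a_wb_w}+\sqrt{(1-a_w)(1-b_w)}\le\sqrt{b_w}+\sqrt{1-a_w}.$$
Averaging over $w$ and using Jensen's inequality yields (4). ∎

### B. Proof of Proposition 2

Write $\mathbf U=U^{\otimes n}$. Let $\mathcal G$ be the set of triples of diagrams $(\alpha,\beta,\eta)$ for $A,B,E$ with $s_\alpha s_\beta/s_\eta\le e^\gamma$. Define
$$W_{\alpha\beta\eta}:=(P^B_\beta\otimes P^E_\eta)\,\mathbf U P_\alpha^A,\qquad W:=\sum_{\mathcal G}W_{\alpha\beta\eta}=\sum_\alpha Q_\alpha\mathbf UP_\alpha^A.$$
Here $Q_\alpha$ is the sum of $P^B_\beta\otimes P^E_\eta$ over the pairs with $(\alpha,\beta,\eta)\in\mathcal G$.

*Distance.* The operators $\mathbf U^\dagger Q_\alpha Q_{\alpha'}\mathbf U$ are permutation-invariant, so they commute with every $P^A_\nu$. Therefore
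$$\Sigma:=W^\dagger W=\sum_\alpha P^A_\alpha\mathbf U^\dagger Q_\alpha\mathbf UP^A_\alpha=\mathbf U^\dagger W,$$
and $\Sigma$ is permutation-invariant.

Let $\rho$ be the normalized projector onto the lowest eigenspace of $\Sigma$. Let $|\Gamma\rangle=\sum_i|i\rangle|i\rangle\in R^{\otimes n}\otimes A^{\otimes n}$ in a product basis. The purification $\Psi=(\mathbb I\otimes\sqrt\rho)|\Gamma\rangle$ lies in $\mathrm{Sym}^n(\mathcal H)$.

On such a vector, permuting the copies of $A$ has the same effect as applying the inverse permutation to the copies of $R$. A permutation and its inverse have the same characters, so $P^A_\alpha\Psi=P^R_\alpha\Psi$. Hence $W\Psi=\mathbf 1\{Z_n\le\gamma\}\mathbf U\Psi$, and $\operatorname{tr}\rho\Sigma=\|W\Psi\|^2\ge1-p$. We conclude that
$$\Sigma\ge(1-p)\mathbb I .$$

Let $\mathcal M$ be the channel with Stinespring isometry $\tilde U:=W\Sigma^{-1/2}$. Then $\mathbf U^\dagger\tilde U=\Sigma^{1/2}\ge\sqrt{1-p}\,\mathbb I$. For every pure input, the two dilated outputs therefore have overlap at least $\sqrt{1-p}$. This gives $\Delta(\mathcal N^{\otimes n},\mathcal M)\le\sqrt p$.

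*Domination.* For an operator $Y$ from $A^{\otimes n}$ to $(BE)^{\otimes n}$, let $\mathsf J(Y):=\operatorname{tr}_{E^{\otimes n}}Y|\Gamma\rangle\langle\Gamma|Y^\dagger$. The nonzero eigenvalues of $\mathsf J(W_{\alpha\beta\eta})$ are those of the complementary marginal
$$\operatorname{tr}_{B^{\otimes n}}W_{\alpha\beta\eta}W_{\alpha\beta\eta}^\dagger\le P^E_\eta\,\operatorname{tr}_{B^{\otimes n}}\!\big[\mathbf UP^A_\alpha\mathbf U^\dagger\big]P^E_\eta\le\frac{\operatorname{tr}P^A_\alpha}{s_\eta}\,P_\eta^E .$$
The last step is (P3). By (P1), $\operatorname{tr}P^A_\alpha\le(n+1)^{d_A^2}s_\alpha$. Also, $\mathsf J(W_{\alpha\beta\eta})$ is supported in the range of $\mathbb I\otimes P^B_\beta$. For a triple in $\mathcal G$, it follows that
$$\mathsf J(W_{\alpha\beta\eta})\le(n+1)^{d_A^2}\frac{s_\alpha}{s_\eta}\,\mathbb I\otimes P^B_\beta\le(n+1)^{d_A^2}e^\gamma\,\mathbb I\otimes\Omega_n^B .$$

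By the Cauchy–Schwarz inequality, $\mathsf J(W)\le|\mathcal G|\sum_{\mathcal G}\mathsf J(W_{\alpha\beta\eta})$. Moreover, $\mathsf J(\tilde U)$ is obtained from $\mathsf J(W)$ by conjugating with the transpose of $\Sigma^{-1/2}$ on $R^{\otimes n}$. Thus
$$\mathsf J(\tilde U)\le\frac{|\mathcal G|^2(n+1)^{d_A^2}e^\gamma}{1-p}\,\mathbb I\otimes\Omega_n^B\le\lambda\,\mathbb I\otimes\tau,\qquad\tau:=\frac{\Omega^B_n}{\operatorname{tr}\Omega^B_n},$$
where (P1) allows $c=2(d_A+d_B+d_E)+d_A^2+d_B^2$. Every pure input is obtained from $|\Gamma\rangle$ by an operator acting on $R^{\otimes n}$. Conjugating by that operator, and then mixing, shows that $\mathcal M$ is $\lambda$-dominated. ∎

## IV. Second-order Asymptotics

### A. Preliminary Results

Let $\xi$ be a standard Gaussian variable, and define
$$q(t):=\max_{\theta\in\Pi}\Pr\big(\sqrt{V(\theta)}\,\xi\ge t\big).$$
For fixed $t$, the probability is monotone in $V(\theta)$, so the maximum is attained at $V_{\min}$ or $V_{\max}$. Hence $q$ is left-continuous. By (2),
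$$t>G(\epsilon)\quad\Longrightarrow\quad q(t)<1-\epsilon. \tag{6}$$

**Proposition 3.** *For every channel and every $t\in\mathbb R$,*
$$\limsup_{n\to\infty}p_n(nC+t\sqrt n)\le q(t).$$

The proof is in Appendix C. In [17], the data are i.i.d. from a known distribution, which fixes the point of linearization. Here the input is an arbitrary symmetric vector, and that point must be extracted from it.

A de Finetti argument does so by setting aside $k$ systems, and it leaves about $n/k$ exceptional systems among the others. Charging a constant for each system of either kind would cost $k+n/k\ge2\sqrt n$, which is too much. We show instead that the $k$ systems contribute at most $kC+o(\sqrt n)$ to $Z_n$, even for $k\approx n^{4/5}$. The remaining systems are then close enough to i.i.d. for the optimality condition to be effective.

### B. Main Results

**Theorem 4.** *For every finite-dimensional quantum channel and every $\epsilon\in(0,1)$,*
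$$\log M^*(n,\epsilon)=nC+\sqrt n\,G(\epsilon)+o(\sqrt n), \tag{7}$$
$$\log S^*(n,\epsilon)=nC+\sqrt n\,G(1-\epsilon^2)+o(\sqrt n). \tag{8}$$

Thus the quantity proposed in [2] is the dispersion of every channel.

The converse uses the common marginal $\rho_T$ only in (5). What is needed there is that the decoder's output is independent of the message when the channel output is replaced by a fixed state. Hence (7) also holds for non-signalling codes.

**Example 1 (Amplitude damping).** Let $U|0\rangle=|00\rangle$ and $U|1\rangle=(|10\rangle+|01\rangle)/\sqrt2$. The only pure input with a pure output is $|0\rangle$, so the channel is not covariant under any irreducible input representation.

Since $\theta^B=\theta^E$, we have $I(\theta)=H(\theta^R)$. Hence $C=\log2$, and $\Pi$ consists of the maximally entangled vectors. For these, $-\log\theta^R-\log\theta^B+\log\theta^E$ takes the values $\log2$, $\log6$ and $\log(2/3)$ with probabilities $1/2$, $1/4$ and $1/4$. Its variance is $\frac12\log^23$, so
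$$\log M^*(n,\epsilon)=n\log2+\sqrt{n/2}\,(\log3)\,\Phi^{-1}(\epsilon)+o(\sqrt n).$$

### C. Proof of the Achievability Part of Theorem 4

The lower bound in (7) is (3).

For (8), fix $t>G(1-\epsilon^2)$. By (6), we can choose $p$ with $q(t)<p<\epsilon^2$. For large $n$, Propositions 2 and 3 give a $\lambda_n$-dominated channel within distance $\sqrt p$ of $\mathcal N^{\otimes n}$, where
$$\log\lambda_n=nC+t\sqrt n+O(\log n). \tag{9}$$
By Lemma 1(b), this channel can be simulated with $\lceil n\lambda_n\rceil$ messages to within $n^{-1/2}$. The total distance is at most $\sqrt p+n^{-1/2}$, which is below $\epsilon$ for large $n$. Letting $t\downarrow G(1-\epsilon^2)$ gives the upper bound in (8).

### D. Proof of the Converse Part of Theorem 4

For (7), fix $t>G(\epsilon)$ and choose $p$ with $q(t)<p<1-\epsilon$. For large $n$, Propositions 2 and 3 again give a $\lambda_n$-dominated channel within distance $\sqrt p$, with $\lambda_n$ as in (9). By (4),
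$$M^*(n,\epsilon)\le\lambda_n\big(\sqrt{1-p}-\sqrt\epsilon\big)^{-2}.$$
Letting $t\downarrow G(\epsilon)$ proves the upper bound in (7).

For (8), fix $0<\epsilon'<1-\epsilon^2$. By Lemma 1(a), an optimal simulation produces an $S^*(n,\epsilon)$-dominated channel. Applying (4) with $p=\epsilon^2$ gives
$$S^*(n,\epsilon)\ge M^*(n,\epsilon')\big(\sqrt{1-\epsilon^2}-\sqrt{\epsilon'}\big)^2 .$$
Now use (3), let $\epsilon'\uparrow1-\epsilon^2$, and use the continuity of $G$. ∎

## Appendix

We first establish the properties of the linearized statistic, then prove a central limit theorem for almost i.i.d. vectors, and finally prove Proposition 3. Throughout, $n\ge2$ and $\ell:=\log n$. All $O(\cdot)$ and $o(\cdot)$ terms are uniform in the states involved. For an operator $Y$ on one copy, $Y^{(j)}$ denotes the sum of its actions on $j$ copies.

### A. Properties of the linearized statistic

For a unit vector $\theta\in\mathcal H$ and $X\in\{R,B,E\}$, put
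$$\hat\theta:=\theta+\frac{\mathbb I}{nd},\qquad\sigma_X:=\theta^X+\frac{\mathbb I}{n}.$$
Since $\mathbb I/d$ is a state, $\hat\theta^X\le\sigma_X$. Define
$$L:=-\log\sigma_R-\log\sigma_B+\log\sigma_E,\qquad K:=U^\dagger LU,$$
$$\mu:=\langle\theta|K|\theta\rangle,\qquad\delta:=C+d_E/n-\mu .$$
These objects depend on $\theta$ and $n$, and $\|L\|\le3\ell$.

**Lemma 5.**

(i) *We have $\|LU|\theta\rangle-\iota(\theta)\|=O(n^{-1/2})$. Consequently $I$ and $V$ are continuous, $\mu=I(\theta)+o(1)$, and $\|(L-\mu)U|\theta\rangle\|^2=V(\theta)+o(1)$.*

(ii) *We have $\delta\ge0$ and $\|(K-\mu)|\theta\rangle\|^2=O(\ell\delta)$.*

Part (ii) is the quantitative form of the first-order optimality condition.

*Proof.* (i) Let $x_i$ be the nonzero eigenvalues of $\theta^X$. Since $\log^2(1+y)\le y$ for $y\ge0$,
$$\big\|(\log\sigma_X-\log\theta^X)U|\theta\rangle\big\|^2=\sum_ix_i\log^2\Big(1+\frac1{nx_i}\Big)\le\frac{d_X}n .$$
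This proves the estimate. It also shows that $\iota$ is a uniform limit of continuous functions on a compact set. The other claims now follow from (1).

(ii) Let $D(\rho\|\sigma):=\operatorname{tr}\rho(\log\rho-\log\sigma)$, where $\sigma$ need not be normalized. For every unit vector $\varphi\in\mathcal H$,
$$\langle\varphi|K|\varphi\rangle=I(\varphi)+D(\varphi^R\|\sigma_R)+D(\varphi^B\|\sigma_B)-D(\varphi^E\|\sigma_E).$$
We have $D(\varphi^E\|\sigma_E)\ge-\log\operatorname{tr}\sigma_E\ge-d_E/n$. By monotonicity in the second argument and data processing,
$$D(\varphi^X\|\sigma_X)\le D(\varphi^X\|\hat\theta^X)\le D(\varphi\|\hat\theta)\le\log(nd)\,\langle\varphi|(\mathbb I-\theta)|\varphi\rangle .$$
Together with $I(\varphi)\le C$, this shows that
$$Y:=(C+d_E/n)\,\mathbb I+2\log(nd)(\mathbb I-\theta)-K\ge0 .$$
In particular, $\delta=\langle\theta|Y|\theta\rangle\ge0$. The vector $Y|\theta\rangle$ is the orthogonal sum $\delta|\theta\rangle-(K-\mu)|\theta\rangle$. Hence
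$$\|(K-\mu)|\theta\rangle\|^2\le\langle\theta|Y^2|\theta\rangle\le\|Y\|\,\delta=O(\ell\delta).\qquad∎$$

We use the following change-of-measure bound. Let $\alpha$ and $\beta$ be commuting positive definite operators, and let $0\le\rho\le a\alpha$. Then
$$\operatorname{tr}\big[\rho\,\mathbf 1\{\log\beta-\log\alpha>u\}\big]\le a\operatorname{tr}\big[\alpha\,\mathbf 1\{\alpha<e^{-u}\beta\}\big]\le ae^{-u}\operatorname{tr}\beta. \tag{10}$$

**Lemma 6.** *Let $1\le j\le n$ and $a\ge1$. Let $\rho$ be a permutation-invariant state on $\mathcal H^{\otimes j}$ with $\rho\le a\hat\theta^{\otimes j}$. Then, for every $u>0$,*
$$\mathsf P_\rho\big(Z_j-L^{(j)}>3u\big)=O\big(a(n+1)^{d_E^2}e^{-u}\big), \tag{11}$$
$$\mathsf P_\rho\big(L^{(j)}>j\mu+6\ell+u\big)\le3a\exp\Big(-\frac{u^2}{18j\ell^2}\Big). \tag{12}$$

*Proof.* By (P2), the six operators $\Omega_j^X$ and $\sigma_X^{\otimes j}$ commute. If $Z_j-L^{(j)}>3u$, then at least one of
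$$\log\sigma_R^{\otimes j}-\log\Omega_j^R,\qquad\log\sigma_B^{\otimes j}-\log\Omega^B_j,\qquad\log\Omega_j^E-\log\sigma_E^{\otimes j}$$
exceeds $u$. For the first two, apply (10) with $\rho^X\le\Omega_j^X$ and $\operatorname{tr}\sigma_X^{\otimes j}\le e^{d_X}$. For the third, apply (10) with $\rho^E\le a\sigma_E^{\otimes j}$ and (P1). This proves (11).

For (12), let $\bar\theta:=\hat\theta/(1+1/n)$, which is a state. Then $\rho\le3a\bar\theta^{\otimes j}$. Under $\bar\theta^{\otimes j}$, the observable $L^{(j)}$ is a sum of i.i.d. variables in $[-3\ell,3\ell]$, each with mean at most $\mu+6\ell/n$. Hoeffding's inequality gives the claim. ∎

### B. A central limit theorem for almost i.i.d. vectors

From now on, $n$ is large and
$$k:=\lceil n^{4/5}\rceil,\qquad m:=n-k,\qquad r:=\lceil n^{1/4}\rceil .$$
When $\{\theta,\mathbb I-\theta\}$ is measured on a copy of $\mathcal H$, we call the second outcome a *defect*. Let $Q_\theta$ be the projector on $\mathcal H^{\otimes m}$ corresponding to at most $r$ defects. Let $\mathcal A_\theta$ be the set of unit vectors $\chi\in\mathrm{Sym}^m(\mathcal H)$ with $Q_\theta\chi=\chi$.

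The eigenvalues of $\hat\theta^{\otimes m}$ on the range of $Q_\theta$ are at least $(nd)^{-r}$. Therefore every $\chi\in\mathcal A_\theta$ satisfies
$$\chi\le Q_\theta\le a_n\hat\theta^{\otimes m},\qquad a_n:=(nd)^r=\exp\big(O(n^{1/4}\ell)\big). \tag{13}$$

**Lemma 7.** *Let $\chi\in\mathcal A_\theta$, and let $Y$ be an operator on $\mathcal H$ with $\langle\theta|Y|\theta\rangle=0$. Then*
$$\|Y^{(m)}\chi\|\le\big(\|Y|\theta\rangle\|+\|Y^\dagger|\theta\rangle\|\big)\sqrt{m(r+1)}+r\|Y\| .$$

*Proof.* Write $Y=|x\rangle\langle\theta|+|\theta\rangle\langle y|+Y'$. Here $x=Y|\theta\rangle$ and $y=Y^\dagger|\theta\rangle$ are orthogonal to $\theta$, and $Y'=(\mathbb I-\theta)Y(\mathbb I-\theta)$.

Suppose $x\neq0$. Choose an orthonormal basis of $\mathcal H$ containing $\theta$ and $x/\|x\|$, and use the corresponding occupation-number basis of $\mathrm{Sym}^m(\mathcal H)$. The operator $(|x\rangle\langle\theta|)^{(m)}$ changes the occupation numbers $(n_\theta,n_x)$ to $(n_\theta-1,n_x+1)$ and multiplies by $\|x\|\sqrt{n_\theta(n_x+1)}$. Distinct basis vectors have orthogonal images. Only basis vectors with $n_x\le r$ occur in $\chi$, so this term contributes at most $\|x\|\sqrt{m(r+1)}$.

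In the same way, $(|\theta\rangle\langle y|)^{(m)}$ has coefficients $\|y\|\sqrt{(n_\theta+1)n_y}\le\|y\|\sqrt{mr}$.

Finally, $Y'^{(m)}$ preserves each subspace with a given set of defect positions. On such a subspace with at most $r$ defects, it is a sum of at most $r$ operators of norm at most $\|Y\|$. ∎

**Lemma 8.** *For every $t\in\mathbb R$,*
$$\limsup_{n\to\infty}\ \sup_\theta\ \sup_{\chi\in\mathcal A_\theta}\mathsf P_\chi\big(L^{(m)}>mC+t\sqrt n\big)\le q(t).$$

*Proof.* Choose $\theta=\theta_n$ and $\chi=\chi_n$ along a subsequence that attains the limit superior. Passing to a further subsequence, we may assume that $\theta_n\to\theta_*$ and that one of the following two cases holds for all $n$.

*Case 1: $\delta\ge n^{-1/3}$.* For large $n$,
$$mC+t\sqrt n\ge m\mu+m\delta-d_E+t\sqrt n\ge m\mu+6\ell+\tfrac12n^{2/3}.$$
By (12) and (13), the probability is at most $3a_n\exp(-n^{1/3}/(72\ell^2))$, which tends to $0$.

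*Case 2: $\delta<n^{-1/3}$.* Then $\mu\to C$, so $\theta_*\in\Pi$ by Lemma 5(i). Put
$$L_0:=L-\mu,\qquad K_0:=K-\mu,\qquad N:=U^\dagger L_0(\mathbb I-UU^\dagger)L_0U\ge0 .$$
Then $U^\dagger L_0^2U=K_0^2+N$, with $\|K_0\|=O(\ell)$ and $\|N\|=O(\ell^2)$. By Lemma 5,
$$\|K_0|\theta\rangle\|^2=O(\ell n^{-1/3}),\qquad v:=\langle\theta|N|\theta\rangle=\|L_0U|\theta\rangle\|^2-\|K_0|\theta\rangle\|^2\to V(\theta_*). \tag{14}$$

Fix $s\in\mathbb R$; the implied constants below may depend on $s$. The characteristic function of $(L^{(m)}-m\mu)/\sqrt n$ at $s$ is $\langle\chi|\Upsilon^{\otimes m}|\chi\rangle$, where $\Upsilon:=U^\dagger e^{isL_0/\sqrt n}U$. Let
$$\Xi:=\frac{is}{\sqrt n}K_0-\frac{s^2}{2n}N .$$
By Taylor expansion, both $\Upsilon$ and $e^\Xi$ equal
$$\mathbb I+\frac{is}{\sqrt n}K_0-\frac{s^2}{2n}(K_0^2+N)+O(\ell^3n^{-3/2}).$$
The operator $\Upsilon$ is a contraction. So is $e^{z\Xi}$ for every $z\ge0$, because $\Xi+\Xi^\dagger\le0$. Telescoping therefore gives
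$$\big\|\Upsilon^{\otimes m}-\exp(\Xi^{(m)})\big\|=O(\ell^3n^{-1/2}). \tag{15}$$

Let $b:=s^2v/(2n)\ge0$ and $Y:=\Xi+b\mathbb I$, so that $\langle\theta|Y|\theta\rangle=0$. We have
$$\exp(\Xi^{(m)})\chi-e^{-mb}\chi=\int_0^1e^{-(1-z)mb}\exp(z\Xi^{(m)})\,Y^{(m)}\chi\,dz ,$$
and the norm of the right side is at most $\|Y^{(m)}\chi\|$.

By (14), both $\|Y|\theta\rangle\|$ and $\|Y^\dagger|\theta\rangle\|$ are $O(\ell^{1/2}n^{-2/3})$. Also, $\|Y\|=O(\ell n^{-1/2})$. Lemma 7 yields
$$\|Y^{(m)}\chi\|=O\big(\ell^{1/2}n^{-1/24}+\ell n^{-1/4}\big)\to0. \tag{16}$$

By (14)–(16) and $m/n\to1$, the characteristic function converges to $\exp(-s^2V(\theta_*)/2)$. By Lévy's continuity theorem, $(L^{(m)}-m\mu)/\sqrt n$ converges in distribution to $\sqrt{V(\theta_*)}\,\xi$. Since $m\mu\le mC+d_E$, the limit superior of the probability is at most $\Pr(\sqrt{V(\theta_*)}\,\xi\ge t)\le q(t)$. ∎

### C. Proof of Proposition 3

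Let $\Psi\in\mathrm{Sym}^n(\mathcal H)$ be a unit vector. Let $Z_k$ act on the first $k$ copies and $Z_m$ on the last $m$. By (P2), the observables $Z_n$, $Z_k$ and $Z_m$, and all the operators $\Omega$ that define them, commute.

We use the standard formula [25] for the projector onto $\mathrm{Sym}^k(\mathcal H)$:
$$P_{\mathrm{sym}}=g_k\int\theta^{\otimes k}\,d\theta,\qquad g_k=\binom{k+d-1}{k}\le(n+1)^d, \tag{17}$$
where $d\theta$ is the unitarily invariant probability measure on unit vectors.

*Step 1: Splitting the statistic.* By (P3), each $\Psi^X$ is dominated both by $\Omega_n^X$ and by $\Omega_k^X\otimes\Omega_m^X$. Apply (10) in both directions with $u=n^{1/3}$. By (P1), the logarithms of these two operators differ by more than $n^{1/3}$ with probability $o(1)$. Hence
$$\mathsf P_\Psi\big(Z_n>Z_k+Z_m+3n^{1/3}\big)=o(1). \tag{18}$$

*Step 2: The first $k$ copies.* Their reduced state is supported on $\mathrm{Sym}^k(\mathcal H)$, so it is at most $P_{\mathrm{sym}}$. By (17),
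$$\mathsf P_\Psi\big(Z_k>kC+n^{9/20}\big)\le g_k\sup_\theta\mathsf P_{\theta^{\otimes k}}\big(Z_k>kC+n^{9/20}\big).$$
Recall that $k\mu\le kC+d_E$. For large $n$, the event on the right implies that either $Z_k-L^{(k)}>3n^{1/3}$ or $L^{(k)}>k\mu+6\ell+\frac12n^{9/20}$.

Lemma 6 applies with $a=1$. It bounds the first probability by $O((n+1)^{d_E^2}e^{-n^{1/3}})$ and the second by $3\exp(-n^{9/10}/(72k\ell^2))$. Both decay faster than any power of $n$. Thus
$$\mathsf P_\Psi\big(Z_k>kC+n^{9/20}\big)=o(1). \tag{19}$$

*Step 3: The last $m$ copies.* By (17), their reduced state is $\int|\Psi_\theta\rangle\langle\Psi_\theta|\,d\theta$, where
$$\Psi_\theta:=\sqrt{g_k}\,\big(\langle\theta|^{\otimes k}\otimes\mathbb I\big)\Psi\in\mathrm{Sym}^m(\mathcal H).$$

Measuring $\{\theta,\mathbb I-\theta\}$ on all $n$ copies of $\Psi$ gives exchangeable outcomes. Given that there are $j$ defects in total, the probability that none lies among the first $k$ copies is at most $(1-k/n)^j$. Therefore, for every $\theta$,
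$$\|(\mathbb I-Q_\theta)\Psi_\theta\|^2\le g_k(1-k/n)^r\le(n+1)^d\exp(-n^{1/20})=o(1).$$

The vector $Q_\theta\Psi_\theta$ is a multiple of an element of $\mathcal A_\theta$, and $\int\|Q_\theta\Psi_\theta\|^2d\theta\le1$. By Minkowski's inequality, uniformly in the threshold $\gamma$,
$$\sqrt{\mathsf P_\Psi(Z_m>\gamma)}\le\sup_\theta\sup_{\chi\in\mathcal A_\theta}\sqrt{\mathsf P_\chi(Z_m>\gamma)}+o(1).$$

For $\chi\in\mathcal A_\theta$, (11) and (13) give $\mathsf P_\chi(Z_m-L^{(m)}>3n^{1/3})=o(1)$, because $\log a_n=o(n^{1/3})$. Lemma 8 now shows that, for every fixed $t'$,
$$\mathsf P_\Psi\big(Z_m>mC+t'\sqrt n+3n^{1/3}\big)\le q(t')+o(1). \tag{20}$$

*Step 4: Conclusion.* Fix $t'<t$. For large $n$, we have $(t-t')\sqrt n\ge6n^{1/3}+n^{9/20}$. The event $Z_n>nC+t\sqrt n$ is then contained in the union of the three events in (18), (19) and (20). These estimates are uniform in $\Psi$, so
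$$\limsup_{n\to\infty}p_n(nC+t\sqrt n)\le q(t').$$
Letting $t'\uparrow t$ and using the left-continuity of $q$ completes the proof. ∎

## References

[1] C. H. Bennett, P. W. Shor, J. A. Smolin, and A. V. Thapliyal, "Entanglement-assisted capacity of a quantum channel and the reverse Shannon theorem," *IEEE Trans. Inf. Theory*, vol. 48, 2002.

[2] N. Datta, M. Tomamichel, and M. M. Wilde, "On the second-order asymptotics for entanglement-assisted communication," *Quantum Inf. Process.*, vol. 15, 2016.

[3] V. Strassen, "Asymptotische Abschätzungen in Shannons Informationstheorie," in *Trans. Third Prague Conf. Inf. Theory*, 1962.

[4] M. Hayashi, "Information spectrum approach to second-order coding rate in channel coding," *IEEE Trans. Inf. Theory*, vol. 55, 2009.

[5] Y. Polyanskiy, H. V. Poor, and S. Verdú, "Channel coding rate in the finite blocklength regime," *IEEE Trans. Inf. Theory*, vol. 56, 2010.

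[6] M. Tomamichel and M. Hayashi, "A hierarchy of information quantities for finite block length analysis of quantum tasks," *IEEE Trans. Inf. Theory*, vol. 59, 2013.

[7] K. Li, "Second-order asymptotics for quantum hypothesis testing," *Ann. Statist.*, vol. 42, 2014.

[8] M. Tomamichel and V. Y. F. Tan, "Second-order asymptotics for the classical capacity of image-additive quantum channels," *Commun. Math. Phys.*, vol. 338, 2015.

[9] C. H. Bennett, I. Devetak, A. W. Harrow, P. W. Shor, and A. Winter, "The quantum reverse Shannon theorem and resource tradeoffs for simulating quantum channels," *IEEE Trans. Inf. Theory*, vol. 60, 2014.

[10] M. Berta, M. Christandl, and R. Renner, "The quantum reverse Shannon theorem based on one-shot information theory," *Commun. Math. Phys.*, vol. 306, 2011.

[11] M. K. Gupta and M. M. Wilde, "Multiplicativity of completely bounded $p$-norms implies a strong converse for entanglement-assisted capacity," *Commun. Math. Phys.*, vol. 334, 2015.

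[12] W. Matthews and S. Wehner, "Finite blocklength converse bounds for quantum channels," *IEEE Trans. Inf. Theory*, vol. 60, 2014.

[13] N. Ramakrishnan, M. Tomamichel, and M. Berta, "Moderate deviation expansion for fully quantum tasks," *IEEE Trans. Inf. Theory*, vol. 69, 2023.

[14] M. Christandl, R. König, and R. Renner, "Postselection technique for quantum channels with applications to quantum cryptography," *Phys. Rev. Lett.*, vol. 102, 2009.

[15] K. Li and Y. Yao, "Reliable simulation of quantum channels: the error exponent," arXiv:2112.04475.

[16] M. X. Cao, N. Ramakrishnan, M. Berta, and M. Tomamichel, "Channel simulation: Finite blocklengths and broadcast channels," *IEEE Trans. Inf. Theory*, vol. 70, 2024.

[17] J. Pan, Y. Li, and V. Y. F. Tan, "Asymptotics of sequential composite hypothesis testing under probabilistic constraints," arXiv:2106.00896.

[18] M. Hayashi, "Universal coding for classical-quantum channel," *Commun. Math. Phys.*, vol. 289, 2009.

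[19] R. Renner, "Symmetry of large physical systems implies independence of subsystems," *Nature Physics*, vol. 3, 2007.

[20] M. Guţă and J. Kahn, "Local asymptotic normality for qubit states," *Phys. Rev. A*, vol. 73, 2006.

[21] K. Fang, X. Wang, M. Tomamichel, and M. Berta, "Quantum channel simulation and the channel's smooth max-information," *IEEE Trans. Inf. Theory*, vol. 66, 2020.

[22] D. Kretschmann, D. Schlingemann, and R. F. Werner, "A continuity theorem for Stinespring's dilation," *J. Funct. Anal.*, vol. 255, 2008.

[23] M. X. Cao, R. Jain, and M. Tomamichel, "Quantum channel simulation in fidelity is no more difficult than state splitting," in *Proc. IEEE ISIT*, 2024.

[24] A. Anshu, V. K. Devabathini, and R. Jain, "Quantum communication using coherent rejection sampling," *Phys. Rev. Lett.*, vol. 119, 2017.

[25] A. W. Harrow, "The church of the symmetric subspace," arXiv:1308.6595.
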